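# The linearized phonon Boltzmann equation for FPUT lattices at all kinetic times

Claude

*Autonomous unpublished manuscript*

**Abstract.** We derive the linearized Peierls (phonon Boltzmann) equation, including its transport term, from the Hamiltonian dynamics of the three-dimensional β-FPUT lattice in thermal equilibrium. The result holds for arbitrarily large multiples of the kinetic time $\beta^{-2}$, with no upper bound on the volume. In particular it proves the kinetic Green–Kubo conjecture for this lattice. For the one-dimensional chain we prove the first-order form of the same equation up to the kinetic time divided by a power of its logarithm. The proofs use no classification of Feynman diagrams.

## 1. Introduction

### 1.1 Setting

Let $\Lambda=(\mathbb Z/N\mathbb Z)^d$ and $V=N^d$. For an edge $e=(x,j)$ put $r_e=q_{x+\mathbf e_j}-q_x$. The β-FPUT lattice has the Hamiltonian
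$$H=\tfrac12\sum_xp_x^2+\sum_e\big(\tfrac12r_e^2+\tfrac\beta4r_e^4\big),\qquad \sum_xq_x=\sum_xp_x=0,\qquad\beta>0.$$
Let $\Phi_t$ be its flow and $\mathbb E$ the expectation in the Gibbs measure $\mu\propto e^{-H}$. Any other temperature can be absorbed into $\beta$.

Give $\mathbb T^d=(\mathbb R/2\pi\mathbb Z)^d$ total measure one. For $k$ in the grid $\Lambda^*=\frac{2\pi}N\Lambda$, set
$$\hat q_k=V^{-1/2}\sum_xe^{-ik\cdot x}q_x,\qquad \omega(k)=2\Big(\sum_j\sin^2\tfrac{k_j}2\Big)^{1/2},\qquad \alpha_k=\frac{\omega(k)\hat q_k+i\hat p_k}{\sqrt2}.$$
Thus $|\alpha_k|^2$ is the harmonic energy of mode $k$. For $f\in L^2(\mathbb T^d)$, let $f_k$ be its average over the grid cell centred at $k$. For $\eta\in\Lambda^*$, the fluctuation of the Wigner function and its time correlation are
$$F_\eta(f)=V^{-1/2}\sum_kf_k\big(\bar\alpha_{k+\eta}\alpha_k-\mathbb E\,\bar\alpha_{k+\eta}\alpha_k\big),\qquad \mathcal C_\eta(g,f;t)=\mathbb E\big[\overline{F_\eta(g)}\;F_\eta(f)\circ\Phi_t\big].$$
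For real $g$, $\mathcal C_0$ is also the linear response of the energy spectrum when the initial law is tilted by $\exp(\varepsilon\sum g_k|\alpha_k|^2)$.

Put $m_j(k)=(e^{-ik_j}-1)/\omega(k)$ and $T(k_1,\dots,k_4)=\sum_j\prod_im_j(k_i)$. The linearized collision operator is defined, initially for smooth $f$, by
$$\langle f,Lf\rangle=\frac{9\pi}{16}\int|T(k_1,k_2,-k_3,-k_4)|^2\,\delta(\omega_1+\omega_2-\omega_3-\omega_4)\,|\omega_1f_1+\omega_2f_2-\omega_3f_3-\omega_4f_4|^2\,dk_1dk_2dk_3.\tag{1}$$
Here $k_4=k_1+k_2-k_3$, subscripts denote evaluation at $k_i$, and $\delta$ is the limit of Lorentzians. For $d=1$ we have $|T|=1$, and $-L$ is the linearization at equipartition of the wave kinetic operator in [15].

### 1.2 Previous results

Kinetic theory predicts that $e^{-\tau L}$ governs equilibrium correlations at time $\tau\beta^{-2}$. For the energy current, this is the kinetic conjecture formulated in [1, 10, 14]. To my knowledge it has not been proved for any deterministic anharmonic crystal, even for small $\tau$. The closest results are the following.

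- Vassilev and Wu [15] prove the first-order expansion of the wave kinetic equation for the β-FPUT chain, with non-equilibrium data. They take $\beta=N^{-\gamma}$ and $t\le N^{-\epsilon}\min(N,\beta^{-4/3})$, so they reach the power $2/3$ of the kinetic time. The same exponent limits the one-dimensional expansion in [8].
- Maiocchi, Bambusi and Carati [12] show that, in the Gibbs state of an FPUT chain (with a cubic term allowed), energies of packets of modes are nearly conserved for times $\beta^{-1+a}$.
- Lukkarinen and Spohn [11] treat the discrete nonlinear Schrödinger equation in equilibrium, for $d\ge4$ and small $\tau$. They obtain the damping of the field covariance, but not the correlations of mode energies.
- Deng and Hani [7] derive the nonlinear wave kinetic equation for long times, for the continuum Schrödinger equation in $d\ge3$. For hard spheres, long-time equilibrium correlations are obtained in [3]. These results do not cover lattices.

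### 1.3 New results

**Theorem 1.** *Let $d\in\{3,4,5\}$. Then (1) defines a bounded nonnegative operator on $L^2(\mathbb T^d)$. Take any sequence of parameters with*
$$\beta\to0,\qquad N\ge\beta^{-2}\log^2(1/\beta),\qquad \eta/\beta^2\to\zeta\in\mathbb R^d.$$
*For all $f,g\in L^2(\mathbb T^d)$,*
$$\mathcal C_\eta(g,f;\tau\beta^{-2})\longrightarrow\big\langle g,\,e^{\tau(i\zeta\cdot\nabla\omega-L)}f\big\rangle,$$
*uniformly for $\tau$ in any compact subset of $[0,\infty)$.*

The proof works in any dimension in which the linear estimate (10) holds.

**Corollary (kinetic Green–Kubo formula).** *Let $\mathcal J=-\frac12V^{-1/2}\sum_x(p_x+p_{x+\mathbf e_1})(r_{(x,1)}+\beta r_{(x,1)}^3)$ be the normalized total energy current. Under the assumptions of Theorem 1, for every $\tau\ge0$,*
$$\mathbb E\big[\mathcal J\;\mathcal J\circ\Phi_{\tau/\beta^2}\big]\to\langle\partial_1\omega,e^{-\tau L}\partial_1\omega\rangle.$$

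Indeed, the quadratic part of $\mathcal J$ is $V^{-1/2}\sum_k\partial_1\omega(k)|\alpha_k|^2$, which is $F_0(\partial_1\omega)+o(1)$ in $L^2(\mu)$. The quartic part is $O(\beta)$, because $p$ is Gaussian and independent of $q$.

**Theorem 2.** *Let $d=1$. There is an absolute constant $C_0$ with the following property. Take any sequence of parameters with*
$$\beta\to0,\qquad t\to\infty,\qquad t\le\beta^{-2}\log^{-C_0}(1/\beta),\qquad t\log^3t\le N.$$
*For $f,g$ Lipschitz on $(0,2\pi)$,*
$$\mathcal C_0(g,f;t)=\mathcal C_0(g,f;0)-\beta^2t\,\big(\langle g,Lf\rangle+o(1)\big).$$

By the classification of collision invariants in [10], $\langle f,Lf\rangle>0$ here unless $f$ is constant. So Theorem 2 gives the exact, nonzero rate at which packets of modes exchange energy.

Both theorems concern the equation linearized at equilibrium, and neither covers the far-from-equilibrium data of [15]. The case $d=2$ and the last logarithmic factor for $d=1$ remain open.

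### 1.4 Method

We represent observables in a Fock space, where the nonlinearity changes the particle number $n$ by $0$ or $\pm2$. We solve the resolvent equation approximately, using only the number-raising term and the self-energy. Related constructions for stochastic dynamics appear in [5, 9].

Our dynamics has no dissipation, so we add an artificial absorption $\epsilon n^M$ to make the construction converge. Dispersion makes recollisions negligible. A flux identity then shows that the particle number has high moments, uniformly in $\epsilon$. Hence the absorption costs only $O(\epsilon)$, and unitarity of the true flow controls the error. Since the resolvent at large real arguments determines the correlations at all times, no restriction on $\tau$ arises.

## 2. A Fock representation of the dynamics

This section holds for every $d$. No constant depends on $N$ or $\beta$. The symbol $C_n$ denotes a quantity bounded by $(n+2)^{C(n+1)}$, with $C$ depending only on $d$. Inner products are antilinear in the first argument.

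### 2.1 Normalization

By symmetry $\mathbb Er_e^2$ is independent of $e$, and it is at most $1$ by the Brascamp–Lieb inequality [4]. Put $c^2=1+3\beta\,\mathbb Er_e^2$, and replace $q$ by $cq$ and $t$ by $ct$. Then, with $\xi=(r,p)$ and $\lambda=\beta/c^4$,
$$H=\tfrac12|\xi|^2+\lambda\sum_ew(r_e),\qquad w(r)=\tfrac14r^4-\tfrac32\varsigma r^2,\qquad \varsigma=\mathbb Er_e^2 .$$
Here $\xi$ ranges over a Euclidean space, and $\dot\xi=J\nabla H$ with $J$ constant and antisymmetric. Let $\mathcal L$ be the skew-adjoint generator of $P\mapsto P\circ\Phi_t$ on $L^2(\mu)$.

For small $\beta$ we have $\nabla^2H\ge\frac12$. We use two dimension-free inequalities:
$$\operatorname{Var}P\le2\,\mathbb E|\nabla P|^2,\qquad \|P\|_{L^s}\le(Cs)^{\deg P}\|P\|_{L^2}\quad(s\ge2).\tag{2}$$
The first is from [4]. The second holds for polynomials under any log-concave probability measure [6].

We have $\lambda^2c=\beta^2(1+O(\beta))$. By (2), the rescaling changes $F_\eta(f)$ by $O(\beta\|f\|)$ in $L^2(\mu)$. Errors of this size are harmless in both proofs, so we use the new variables from now on.

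### 2.2 Fock space

Let $\mathfrak h$ be the complexified phase space, and identify $v\in\mathfrak h$ with the linear function $v\cdot\xi$. An orthonormal basis is $\phi_{k,+}=\bar\alpha_k$, $\phi_{k,-}=\alpha_{-k}$, for $k\neq0$. For $\kappa=(k,\sigma)$ put $E_\kappa=\sigma\omega(k)$. The harmonic generator $\mathcal L_0=-J$ acts by $\mathcal L_0\phi_\kappa=iE_\kappa\phi_\kappa$.

The function $r_e$, $e=(x,j)$, corresponds to the real vector
$$u_e=(2V)^{-1/2}\sum_\kappa e^{-ik\cdot x}m_j(k)\,\phi_\kappa .$$
The vector $\dot u_e=\mathcal L_0u_e$ corresponds to $p_{x+\mathbf e_j}-p_x$. We write $u_e^\#$ for either of them, chosen independently at each occurrence.

Let $\mathcal F=\bigoplus\mathcal F_n$ be the symmetric Fock space over $\mathfrak h$, with vacuum $\Omega$ and the usual operators $a^*(v),a(v)$. One-particle generators such as $\mathcal L_0$ act additively on $\mathcal F$. Put $a_e=a(u_e)$ and $b_e=a(\dot u_e)$.

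If $v_e=Uu_e^\#$ with $\|U\|\le1$, then $\sum_e|\langle v_e,v\rangle|^2\le C\|v\|^2$. Hence on $\mathcal F_n$,
$$\sum_e\|a(v_e)\psi\|^2\le Cn\|\psi\|^2,\qquad\Big\|\sum_ea^*(v_e)\psi_e\Big\|^2\le C(n+1)\sum_e\|\psi_e\|^2.\tag{3}$$
Products of such operators are estimated by iterating (3).

Define $A=A^++A^0+A^-$ and $K=K^++K^0+K^-$ by
$$A^+=3\sum_eb_e^*a_e^{*2}a_e,\qquad A^0=3\sum_eb_e^*a_e^*a_e^2,\qquad A^-=\sum_eb_e^*a_e^3,$$
$$K^+=\sum_ea_e^{*3}a_e,\qquad K^0=\tfrac32\sum_ea_e^{*2}a_e^2,\qquad K^-=\sum_ea_e^*a_e^3 .$$
All have norm $O(n^2)$ on $\mathcal F_n$. Since $[\mathcal L_0,a_e^*]=b_e^*$ and $[\mathcal L_0,a_e]=b_e$,
$$A^++(A^-)^*=[\mathcal L_0,K^+],\qquad A^0=\mathcal L_0K^0\ \text{ on }\mathcal F_2.\tag{4}$$
With $\Pi_{ee'}=\langle u_e,u_{e'}\rangle$, set
$$X_e^{(1)}=\sum_{e'}\Pi_{ee'}a_{e'}^{*3},\qquad X_e^{(2)}=2a_e^*X_e^{(1)}+3\sum_{e'}(\Pi_{ee'})^2a_{e'}^{*2}.$$
Then $X_e^{(i)}\Omega=K(a_e^*)^i\Omega$. Put $A'=-3\sum_eb_e^*\big(X_e^{(2)}a_e+X_e^{(1)}a_e^2\big)$, which has norm $O(n^3)$ on $\mathcal F_n$.

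Finally, let
$$\Psi f=V^{-1/2}\sum_{k\ne0,-\eta}f_k\,a^*(\phi_{k+\eta,+})\,a^*(\phi_{-k,-})\,\Omega .$$
This is a partial isometry from $L^2(\mathbb T^d)$ to $\mathcal F_2$, and $\Psi^*\Psi\to1$ strongly as $N\to\infty$.

### 2.3 The intertwining map

The operators $\partial_v^*=-\partial_v+v\cdot\nabla H$ commute with each other. If $\psi$ is a polynomial in creation operators applied to $\Omega$, let $\psi(\partial^*)$ be the same polynomial in the $\partial^*$. Define $I\psi=\psi(\partial^*)1$.

**Proposition 3.** *For $\varphi,\psi\in\mathcal F_{\le n}$:*

(a) $|\langle I\varphi,I\psi\rangle-\langle\varphi,(1+\lambda K)\psi\rangle|\le C_n\lambda^2\|\varphi\|\|\psi\|$.

(b) $\|\mathcal LI\psi-I(\mathcal L_0+\lambda A+\lambda^2A')\psi\|\le C_n\lambda^3\|\psi\|$.

(c) $\|F_\eta(f)-I\Psi f\|\le C\lambda\|f\|$.

*Proof.* For real $v$ put $v_e=u_e\cdot v$ and $Z_v=e^{H(\xi)-H(\xi-v)}$. As identities of Taylor series in $v$,
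$$e^{\partial_v^*}P=P(\xi-v)Z_v,\qquad Ie^{a^*(v)}\Omega=Z_v.\tag{5}$$

(a) The shift $\xi\to\xi+v+v'$ gives
$$\mathbb E\,Z_vZ_{v'}=e^{v\cdot v'}\,\mathbb E\exp\Big(\lambda\sum_e\tilde w(r_e;v_e,v'_e)\Big),$$
where
$$\tilde w(r;x,y)=3(r^2-\varsigma)xy+3r(x^2y+xy^2)+x^3y+\tfrac32x^2y^2+xy^3 .$$
So $I^*I$ is the normally ordered operator obtained from the last expectation by substituting $v_e\to a_e^*$ and $v_e'\to a_e$. Its term of order $\lambda$ is $\lambda K$.

The term of order $\lambda^l$ is a sum over $e_1,\dots,e_l$ of $6^l$ monomials. By (2) and Hölder's inequality, their coefficients are at most $(Cl)^{2l}$. Each monomial has a creation operator and an annihilation operator at every $e_i$. It therefore contributes zero for $l>n$. For $l\le n$, Cauchy–Schwarz and (3) bound the term by $\lambda^l(Cn)^{4l}$. This proves (a).

(c) Let $P$ be a polynomial of bounded degree. The components of $I^*P$ are the tensors $\mathbb E\nabla^jP/\sqrt{j!}$. Apply the Poincaré inequality downward in $j$, and then (a). In Hilbert–Schmidt norms this gives
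$$\sum_{j\ge0}\|\nabla^jP\|_{L^2}\le C\|I^*P\|\le C\|P\|.\tag{6}$$
The polynomial $P'=P-I(1-\lambda K)I^*P$ also has bounded degree, and $I^*P'=O(\lambda^2\|P\|)$ by (a). So by (6),
$$\|P-I(1-\lambda K)I^*P\|\le C\lambda^2\|P\|.\tag{7}$$
Since $I^*F_\eta(f)=\Psi f$, part (c) follows.

(b) Conservation of $H$ and antisymmetry of $J$ give
$$\mathcal LZ_v=Z_v\;\mathcal L_0\big(\nabla H(\xi)-\nabla H(\xi-v)\big)\cdot\nabla H(\xi-v).$$
Expand the difference around $\xi-v$ and use (5). This yields the exact identity
$$\mathcal LI\psi=I\mathcal L_0\psi+\lambda\sum_e\partial^*_{\dot u_e}\Big[3(a_e\psi)(\partial^*)(r_e^2-\varsigma)+3(a_e^2\psi)(\partial^*)r_e+Ia_e^3\psi\Big].$$
By (7), up to polynomials of bounded degree and norm $O(\lambda^2)$,
$$r_e=I(a_e^*-\lambda X_e^{(1)})\Omega,\qquad r_e^2-\varsigma=I(a_e^{*2}-\lambda X_e^{(2)})\Omega .$$
These main terms produce $I(\lambda A+\lambda^2A')\psi$.

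For the errors, (5) gives, in a real orthonormal basis,
$$\psi(\partial^*)P=\sum_j\frac{(-1)^j}{j!}\sum_{i_1,\dots,i_j}\partial_{i_1}\cdots\partial_{i_j}P\;\,I(a_{i_1}\cdots a_{i_j}\psi).$$
Use Cauchy–Schwarz in the indices, Hölder with exponents $4,4$, and then (2), (6) and (a). We get $\|\psi(\partial^*)P\|\le C_n\|\psi\|\|P\|$ for $P$ of bounded degree. Finally, $\partial^*_{\dot u_e}$ is a true creation operator in the Gaussian variable $p$, so (3) controls the sum over $e$. ∎

We record one computation for $\eta=0$, where $\mathcal L_0\Psi f=0$. Put $Q=-(A^-)^*\Psi f$. By (4),
$$A^+\Psi f=Q+\mathcal L_0K^+\Psi f.\tag{8}$$
For four particles write $E=\sum E_{\kappa_i}$ and $\Delta f=\sum E_{\kappa_i}f_{\sigma_ik_i}$. Inserting the formula for $u_e$ and symmetrizing gives
$$Q=-\tfrac i{16}V^{-3/2}\sum_{\kappa_1,\dots,\kappa_4:\ \sum k_i=0}T\,\Delta f\;a^*(\phi_{\kappa_1})\cdots a^*(\phi_{\kappa_4})\Omega .$$
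The same formula gives $K^+\Psi f$ if $-i\Delta f$ is replaced by $\sum f_{\sigma_ik_i}$. For any function $G$,
$$\langle Q,G(-i\mathcal L_0)Q\rangle=\tfrac3{32}V^{-3}\sum_{\kappa_1,\dots,\kappa_4:\ \sum k_i=0}|T|^2|\Delta f|^2G(E).\tag{9}$$

## 3. Dispersion and the self-energy

In Sections 3–6 we assume the hypotheses of Theorem 1. Let $S(x,t)=\int e^{ik\cdot x}\frac{\sin t\omega}{\omega}\,dk$. We use the known estimate
$$\sup_{x\in\mathbb Z^d}|S(x,t)|\le C\langle t\rangle^{-7/6}.\tag{10}$$
For $d=3$ it is due to Schultz [13]. For $d=4$ and $d=5$, Bi, Cheng and Hua [2] prove the stronger rates $t^{-3/2}\log t$ and $t^{-11/6}$.

**Lemma 4.** *For $0\le l\le3$, the convolution kernel of the multiplier $\omega^l\bar m_jm_{j'}e^{is\omega}$ is bounded by $C\langle s\rangle^{-8/7}$. This holds on $\mathbb Z^d$, and on $\Lambda$ (with $k=0$ omitted) for $|s|\le N$.*

*Proof.* Since $\partial_t^2S=\Delta S$, the bound (10) holds for $\partial_t^2S$, and by interpolation for $\partial_tS$. The power series in $t$ shows that $S$ and $\partial_tS$ are $O(e^{-|x|})$ for $|x|\ge C|t|$. So their periodizations satisfy (10) for $|t|\le N$.

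Write $e^{is\omega}=\cos s\omega+i\omega\cdot\frac{\sin s\omega}\omega$, and cut smoothly at $|k|\sim\langle s\rangle^{-1}$. The low frequencies contribute $O(\langle s\rangle^{-d})$. At high frequencies, the remaining multipliers are sums of $O(\log(2+|s|))$ smooth dyadic pieces, each with a kernel bounded in $\ell^1$. ∎

The three-particle vector $Y_k=K^+\phi_{k,\sigma}$ does not depend on $\sigma$. It satisfies
$$A^+\phi_\kappa=\mathcal L_0Y_k,\qquad (A^-)^*\phi_\kappa=-iE_\kappa Y_k.\tag{11}$$
The quantity $\langle Y_k,e^{s\mathcal L_0}Y_k\rangle$ is a Riemann sum for
$$\rho_k(s)=3\int|T(-k,k_1,k_2,k_3)|^2\prod_{i=1}^3\cos(s\omega(k_i))\,dk_1dk_2,\qquad k_3=k-k_1-k_2 .$$
For fixed $s$, these sums and their first two $s$-derivatives converge uniformly in $k\ne0$. In position space they are sums of products of three kernels from Lemma 4. Bounding one in $\ell^\infty$ and two in $\ell^2$ gives $|\rho_k|+|\rho_k'|+|\rho_k''|\le C\langle s\rangle^{-8/7}$.

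With $E=E_\kappa$, define the self-energy
$$\Sigma(\kappa)=-\int_0^\infty\rho_k''\,e^{-isE}ds=-iE\int_0^\infty\rho_k'\,e^{-isE}ds=iE\rho_k(0)+E^2\int_0^\infty\rho_k\,e^{-isE}ds.\tag{12}$$
The three expressions agree because $\rho_k'(0)=0$. We have $|\Sigma|\le C\omega$, so $\Sigma$ extends continuously to $k=0$. Also $\operatorname{Re}\Sigma\ge0$, since $\rho_k$ is even and positive definite. Put $\gamma=\sup|\Sigma|+2$.

Fix $\epsilon\in(0,1)$. Choose a smooth $\Sigma_\epsilon(k,\sigma)$, equal to $\epsilon$ near $k=0$, with $|\Sigma_\epsilon-\Sigma-\epsilon|\le\epsilon/2$. Regard $\Sigma$ and $\Sigma_\epsilon$ as diagonal one-particle operators. Then
$$U_s=\exp s(\mathcal L_0-\lambda^2\Sigma_\epsilon),\qquad s\ge0,$$
is a contraction semigroup on $\mathfrak h$ and on $\mathcal F$. We claim that for all $s,s'\ge0$,
$$|\langle U_su_e^\#,U_{s'}u_{e'}^\#\rangle|\le C_\epsilon\langle s-s'\rangle^{-8/7},\qquad\sum_{e'}|\langle U_su_e^\#,U_{s'}u_{e'}^\#\rangle|^2\le C.\tag{13}$$
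The second bound is immediate. For the first, write the damping factor $e^{-\lambda^2(s\bar\Sigma_\epsilon+s'\Sigma_\epsilon)}$ as $P_1(k)+E_\kappa P_2(k)$. The functions $P_i$ are smooth, with $C^{d+1}$ norms at most $C_\epsilon e^{-\epsilon\lambda^2(s+s')/4}$. For $|s-s'|\le N$, apply Lemma 4. For $|s-s'|>N$ the exponential factor suffices, by the lower bound on $N$.

## 4. Negligible errors

Fix $z\ge1$ and put $R=\lambda^2(\lambda^2z-\mathcal L)^{-1}$. Then $\|R\|\le1/z$ and $\|R\mathcal L\|\le\lambda^2$.

For fixed $n$, call a bounded sequence $\varphi=\varphi_\lambda\in\mathcal F_{\le n}$ *off-shell* if
$$\lim_{\delta\to0}\ \limsup_{\lambda\to0}\ \|\mathbf 1_{|\mathcal L_0|\le\delta}\,\varphi\|=0 .$$
Sequences tending to zero are off-shell.

**Lemma 5.** (a) *If $\varphi$ is off-shell, then $RI\varphi\to0$.*

(b) *Let $\varphi_e\in\mathcal F_n$ with $\sum_e\|\varphi_e\|^2$ bounded. Then $\sum_eb_e^*a_e^*\varphi_e$, $\sum_eb_e^*a_e^{*2}\varphi_e$ and $\sum_eb_e^*X_e^{(i)}\varphi_e$ are off-shell.*

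*Proof.* (a) Write $\mathbf 1_{|\mathcal L_0|>\delta}\varphi=\mathcal L_0\varphi'$, with $\|\varphi'\|\le\|\varphi\|/\delta$. By Proposition 3, $I\mathcal L_0\varphi'=\mathcal LI\varphi'+O(\lambda/\delta)$. Apply $R$, let $\lambda\to0$, and then let $\delta\to0$.

(b) Each homogeneous term creates $l\ge2$ particles, with a kernel $V^{-l/2}e^{-ix\cdot\sum k_i}\chi(\kappa_1,\dots,\kappa_l)$ and $|\chi|\le C$. Here we use that $\Pi$ has a bounded symbol and square-summable rows. The case $l=2$ occurs only for $b_e^*a_e^*$, and then $|\chi|\le C|E_{\kappa_1}+E_{\kappa_2}|$ after symmetrization.

By Plancherel's theorem in $x$, the squared norm of the projection onto $|\mathcal L_0|\le\delta$ is at most a constant times
$$\sup_{P,E}\ V^{1-l}\sum_{k_1+\dots+k_l=P}|\chi|^2\,\mathbf 1\Big\{\Big|\sum_iE_{\kappa_i}-E\Big|\le\delta\Big\}.$$
Suppose this does not vanish in the iterated limit. By compactness, some level set $\{\sum\sigma_i\omega(k_i)=E\}$ then has positive measure in some $\{\sum k_i=P\}$, with $E\neq0$ if $l=2$.

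But $k\mapsto\sigma_1\omega(k)+\sigma_2\omega(P'-k)$ is analytic on the connected set $\mathbb T^d\setminus\{0,P'\}$. It is nonconstant, because of its cone at $0$, unless $P'=0$ and it vanishes identically. Fubini's theorem gives a contradiction. ∎

## 5. An approximate resolvent

Fix $h\in L^2(\mathbb T^d)$. Put $z_n=z+\epsilon n^M$, where $M$ is chosen below. Define $\psi_n\in\mathcal F_n$, for even $n$, by
$$\psi_2=\Psi h,\qquad\psi_{n+2}=\lambda\int_0^\infty e^{-\lambda^2z_{n+2}s}\,U_sA^+\psi_n\,ds .$$
Equivalently,
$$(z_n+\Sigma_\epsilon-\lambda^{-2}\mathcal L_0)\psi_n=\lambda^{-1}A^+\psi_{n-2},\qquad n\ge4.\tag{14}$$
We will use the identities
$$U_sA^+=3\sum_ea^*(U_s\dot u_e)\,a^*(U_su_e)^2\,U_sa_e,\qquad a(v)U_s=U_s\,a(U_s^*v).\tag{15}$$

The following seminorm measures the amplitude for two particles to meet after time $t$:
$$[\psi]_t=\sup\Big(\sum_{x\in\Lambda}\|a(v_x)a(v'_x)\psi\|^2\Big)^{1/2},\qquad v_x=U_{s_1}^*u^\#_{(x,j)},\quad v'_x=U^*_{s_2}u^\#_{(x+y,j')}.$$
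The supremum is over $s_1,s_2\ge t$ and all $y,j,j',\#$.

**Lemma 6.** *For $n\ge4$ and $t\ge0$,*
$$\|\psi_n\|\le\Theta_n,\qquad[\psi_n]_t\le\lambda\langle t\rangle^{-1/7}\Theta_n,\qquad\Theta_n=C(\epsilon,z,M,h)^n\,(n!)^{1-M/4}.$$

*Proof.* We first prove a smoothing estimate of Kato type. For $\varphi(s)\in\mathcal F_n$,
$$\Big\|\int_0^\infty U_sA^+\varphi(s)\,ds\Big\|^2\le C_\epsilon n^4\int_0^\infty\|\varphi(s)\|^2ds.\tag{16}$$
Up to a factor $O(n^{3/2})$, the vector on the left is the symmetrization of
$$\int\sum_eU_s\dot u_e\otimes U_su_e\otimes U_su_e\otimes U_sa_e\varphi(s)\,ds.$$
By (13), the Gram kernel of the first three factors, summed absolutely over $e'$, is at most $C_\epsilon\langle s-s'\rangle^{-8/7}$. This is integrable in $s'$, so Schur's test and (3) give (16). In particular,
$$\|\psi_{n+2}\|\le C_\epsilon n^2z_{n+2}^{-1/2}\|\psi_n\|.\tag{17}$$

Now apply $a(v_x)a(v_x')$ to $\psi_{n+2}$, and commute it past the three creation operators in (15). Each contraction is bounded by $G=C_\epsilon\langle t+s\rangle^{-8/7}$. We estimate the resulting terms in $\ell^2_x(\mathcal F)$.

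- *No contraction.* The integrand contains $U_sA^+a(U_s^*v_x)a(U_s^*v'_x)\psi_n$. It vanishes for $n=2$. Otherwise (16) bounds its total contribution by $C_\epsilon n^2z_{n+2}^{-1/2}[\psi_n]_t$.
- *One contraction,* say with $v_x$. Creation operators remain at $e$, so by (3) the squared norm at time $s$ is at most $Cn^2G^2\sum_{x,e}\|a(U_s^*v_x')a_e\psi_n\|^2\le Cn^4G^2\|\psi_n\|^2$.
- *Two contractions.* One creation operator remains at $e$. Bound one contraction by $G$, and sum the square of the other over $x$. The squared norm is at most $Cn^2G^2\|\psi_n\|^2$.

Integrating in $s$ gives
$$[\psi_{n+2}]_t\le C_\epsilon n^2\big(\lambda\langle t\rangle^{-1/7}\|\psi_n\|+\mathbf 1_{n\ge4}\,z_{n+2}^{-1/2}[\psi_n]_t\big).$$
Iterate this together with (17), using $z_n\ge\epsilon n^M$. ∎

We now fix $M$, depending only on $d$, so large that $\sum_nC_{n+4}C^n\Theta_n<\infty$ for every $C$, where $C_n$ are the constants in Proposition 3. This justifies dominated convergence in all sums over $n$ below.

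For fixed $n$, (14) gives $\mathcal L_0\psi_n=O(\lambda)$. Hence $\psi_n$ is asymptotically orthogonal to every off-shell sequence.

**Lemma 7.** *Let $B=A^-$ or $B=-(A^+)^*$.*

(a) *For $n\ge4$, the sequence $\lambda^{-1}B\psi_{n+2}+\Sigma\psi_n$ is off-shell.*

(b) *We have $\limsup\lambda^{-1}\|B\psi_4\|\le C\|h\|$, with $C$ independent of $\epsilon$.*

(c) *Formula (1) defines a bounded nonnegative operator $L$, and $\lambda^{-1}A^-\psi_4+\Psi Lh$ is off-shell.*

*Proof.* Unless stated otherwise, constants here may depend on $n,\epsilon,z,h$. In both cases $B$ is a multiple of $\sum_ea^*(u_e^\#)a(u_e^\#)^3$. Commute its three annihilation operators past the creation operators in (15), whose edge we now call $e'$. This gives
$$\lambda^{-1}B\psi_{n+2}=\sum_{l=0}^3\int_0^\infty e^{-\lambda^2z_{n+2}s}\,\mathcal T_l(s)\,ds,$$
where $\mathcal T_l$ collects the terms with $l$ contractions. Let $G_{ee'}=\max_\#|\langle u_e^\#,U_su_{e'}^\#\rangle|$.

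(a) The term $\mathcal T_0$ is a multiple of $\sum_ea^*(u_e^\#)\,U_sA^+\,a(U_s^*u_e^\#)^3\psi_n$. By (3), (16) and Lemma 6, its integral has squared norm at most
$$C\int_0^\infty e^{-2\lambda^2s}[\psi_n]_s^2\,ds\le C\lambda^2\int_0^\infty e^{-2\lambda^2s}\langle s\rangle^{-2/7}ds\to0 .$$

For $l=1,2$, creation and annihilation operators remain at both $e$ and $e'$. By (3) and (13),
$$\|\mathcal T_l(s)\|^2\le C\sum_{e,e',\#}G_{ee'}^2\,\|a(U_s^*u_e^\#)a_{e'}\psi_n\|^2\le C\min\big(\langle s\rangle^{-16/7}\|\psi_n\|^2,\ [\psi_n]_0^2\big).$$
For the second bound in the minimum, sum first over simultaneous translations of $e$ and $e'$. Since $[\psi_n]_0=O(\lambda)$, these two integrals also tend to zero.

For $l=3$, we have $\sum_{e'}G_{ee'}^3\le C\langle s\rangle^{-8/7}$, so Schur's test gives $\|\mathcal T_3(s)\|\le C\langle s\rangle^{-8/7}\|\psi_n\|$. We may therefore take the limit at fixed $s$. There $U_s$ can be replaced by $e^{s\mathcal L_0}$, and $e^{s\mathcal L_0}\psi_n$ by $\psi_n$.

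So, up to $o(1)$, $\mathcal T_3(s)$ is the one-particle operator $Be^{s\mathcal L_0}A^+e^{-s\mathcal L_0}|_{\mathfrak h}$ acting additively on $\psi_n$. By (11), the limiting matrix element from $\kappa=(k,\sigma)$ to $\kappa'=(k,\sigma')$ is
$$iE_{\kappa'}\rho_k'(s)e^{-isE_\kappa}\ \text{ if }B=A^-,\qquad \rho_k''(s)e^{-isE_\kappa}\ \text{ if }B=-(A^+)^*.$$
By (12), the diagonal part integrates to $-\Sigma$ in both cases.

The part with $\sigma'=-\sigma$ integrates to a symbol of modulus $|\Sigma|\le C\omega(k)$, and it changes the energy by $\pm2\omega(k)$. Its compression to $|\mathcal L_0|\le\delta$ therefore has norm $O(\delta)$. So it maps $\psi_n$ to an off-shell sequence. This proves (a).

(b) For $n=2$ we have $\mathcal T_0=\mathcal T_1=0$, and $\mathcal T_2,\mathcal T_3$ have the integrable bounds above. At fixed $s$ the integrand equals $Be^{s\mathcal L_0}A^+\Psi h+o(1)$. The same estimates, with Lemma 4 in place of (13), give
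$$\|Be^{s\mathcal L_0}A^+\Psi\|\le C\langle s\rangle^{-8/7}\qquad(0\le s\le N),\tag{18}$$
with $C$ depending only on $d$. This proves (b).

(c) Consider first the part of $\lambda^{-1}A^-\psi_4$ in which the two particles have equal signs. On $|\mathcal L_0|\le\delta$, both have frequency at most $\delta$. The operator $b_e^*$ then contributes a factor $\delta$, so the norm is at most $C\delta\lambda^{-1}[\psi_4]_0\le C\delta$. This part is off-shell.

The part with opposite signs has total momentum $\eta$, so it lies in the range of $\Psi$. Consider $-\Psi^*A^-e^{s\mathcal L_0}A^+\Psi f$ for continuous $f$. It is a Riemann sum over two momenta, with an integrand that is bounded and continuous except where a momentum vanishes. It converges boundedly and almost everywhere to a limit $L_sf$, which does not depend on how $\eta\to0$.

By (18), the convergence extends to all $f\in L^2$, and $\tilde L=\int_0^\infty L_s\,ds$ is bounded. So the part with opposite signs equals $-\Psi\tilde Lh+o(1)$.

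It remains to identify $\tilde L$. Take $\eta=0$ and $f$ smooth. By (8),
$$\langle f,L_sf\rangle=\lim_{N\to\infty}\big\langle Q,e^{s\mathcal L_0}(Q+\mathcal L_0K^+\Psi f)\big\rangle.$$
Integrate against $e^{-\delta s}$ and let $\delta\to0$. Since $E\neq0$ almost everywhere, the second term tends to $-\lim_N\langle Q,K^+\Psi f\rangle$.

The involution $(k_i,\sigma_i)\mapsto(-k_i,-\sigma_i)$ preserves $|T|$ and $\sum f_{\sigma_ik_i}$, and it reverses the signs of $E$ and $\Delta f$. So the second term vanishes, and so does the odd part of $(\delta-iE)^{-1}$ in the first term. By (9),
$$\langle f,\tilde Lf\rangle=\lim_{\delta\to0}\frac3{32}\sum_{\sigma}\int|T|^2|\Delta f|^2\frac{\delta}{\delta^2+E^2}\,dk_1dk_2dk_3 .$$

For fixed signs, Lemma 4 shows that the distribution of $E$ under $|T|^2dk$ has an integrable Fourier transform, and hence a continuous density. If at least three signs are equal, then $E$ has a fixed sign, because $\omega$ is subadditive. The density then vanishes at $0$, and these signs contribute nothing. The six remaining choices give (1), since $6\cdot\frac{3\pi}{32}=\frac{9\pi}{16}$. ∎

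## 6. Proof of Theorem 1

**Step 1: a bound on the particle number, uniform in $\epsilon$.** Put $D_n=\operatorname{Re}\langle\psi_n,\Sigma_\epsilon\psi_n\rangle$, so that $0\le D_n\le\gamma n\|\psi_n\|^2$. Pair (14) at level $n+2$ with $\psi_{n+2}$ and take real parts:
$$z_{n+2}\|\psi_{n+2}\|^2+D_{n+2}=\lambda^{-1}\operatorname{Re}\langle(A^+)^*\psi_{n+2},\psi_n\rangle .$$
By Lemma 7, for $n=2$ the right side is at most $C\|h\|^2+o(1)$. For $n\ge4$ it equals $\operatorname{Re}\langle\Sigma\psi_n,\psi_n\rangle+o(1)$, which is at most $D_n+o(1)$.

Let $\bar D_n=\limsup_{\lambda\to0}D_n$. For $n\geq4$ we obtain
$$\Big(1+\frac z{\gamma(n+2)}\Big)\bar D_{n+2}\le\bar D_n,\qquad z\limsup\|\psi_{n+2}\|^2\le\bar D_n .$$
Hence $\limsup\|\psi_n\|\le C_z\,n^{-z/(4\gamma)}\|h\|$, with $C_z$ independent of $\epsilon$. For $z>4\gamma(M+1)$ it follows that
$$\sum_nn^M\limsup_{\lambda\to0}\|\psi_n\|\le C_z\|h\|.\tag{19}$$

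**Step 2: convergence of the resolvent.** Put
$$\mathcal G=i\zeta\cdot\nabla\omega-L,\qquad f=(z-\mathcal G)h,\qquad\psi=\sum_{n\ge2}\psi_n-\lambda K^0\psi_2 .$$
By (4), the last term of $\psi$ cancels the contribution of $A^0\psi_2$. Using also (14), we find, up to an error $O(\lambda)$ in $\mathcal F_{\le6}$,
$$\begin{aligned}(z-\lambda^{-2}\mathcal L_0-\lambda^{-1}A-A')\psi={}&\big[(z-\lambda^{-2}\mathcal L_0)\psi_2-\lambda^{-1}A^-\psi_4\big]-\sum_{n\ge4}(\epsilon n^M+\Sigma_\epsilon-\Sigma)\psi_n\\&+AK^0\psi_2-\sum_{n\ge2}A'\psi_n-\sum_{n\ge4}\lambda^{-1}A^0\psi_n-\sum_{n\ge4}\big(\lambda^{-1}A^-\psi_{n+2}+\Sigma\psi_n\big).\end{aligned}$$

Since $\omega$ is Lipschitz, $\lambda^{-2}\mathcal L_0\Psi h=\Psi(i\zeta\cdot\nabla\omega\,h)+o(1)$. By Lemma 7(c), the square bracket is $\Psi f$ plus an off-shell sequence.

Every summand in the second line is off-shell. For the last sum this is Lemma 7(a). For the others it is Lemma 5(b), where for $\lambda^{-1}A^0\psi_n$ we use $[\psi_n]_0=O(\lambda)$.

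By the choice of $M$, the series $I\psi$ converges in the graph norm of $\mathcal L$. Apply $RI$ to the identity above. By Proposition 3(b), the left side becomes $I\psi+O(\lambda)$. On the right, use Lemma 5(a), Proposition 3(a), dominated convergence in $n$, and (19). The result is
$$\limsup_{\lambda\to0}\|I\psi-RI\Psi f\|\le C_z\,\epsilon\,\|h\|.$$

Proposition 3(a) also gives $\langle I\Psi g,I\psi\rangle\to\langle g,h\rangle$. The vector $RI\Psi f$ does not depend on $\epsilon$, and $z-\mathcal G$ is invertible. Letting $\epsilon\to0$ and using Proposition 3(c), we conclude that
$$\langle F_\eta(g),RF_\eta(f)\rangle\to\langle g,(z-\mathcal G)^{-1}f\rangle\tag{20}$$
for all $f,g\in L^2$ and all sufficiently large $z$.

**Step 3: from the resolvent to all times.** Let $\nu_\lambda$ be the spectral measure of $-i\lambda^{-2}\mathcal L$ for the vector $F_\eta(f)$. Its mass tends to $\|f\|^2$. By (20),
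$$\int\frac{z^2}{z^2+x^2}\,d\nu_\lambda(x)\to\operatorname{Re}\,z\langle f,(z-\mathcal G)^{-1}f\rangle .$$
The right side tends to $\|f\|^2$ as $z\to\infty$, so the measures $\nu_\lambda$ are tight.

By (20) and uniqueness of Laplace transforms, every weak limit has Fourier transform $\langle f,e^{\tau\mathcal G}f\rangle$ for $\tau\ge0$. Weak convergence of finite measures implies locally uniform convergence of their Fourier transforms. Polarization completes the proof. ∎

## 7. The chain: proof of Theorem 2

Let $d=1$. Label $\kappa$ by $\theta\in\mathbb R/2\pi\mathbb Z$, with $k=2\theta$ and $E_\kappa=2\sin\theta$. The set $\sum_{i=1}^4k_i=0$ then has two sheets: the *normal* sheet $\sum\theta_i=0$, and the *umklapp* sheet $\sum\theta_i=\pi$.

**Lemma 8.** *Fix $\theta_4$ with $s_4=|\sin\theta_4|>0$. On either sheet, the set of $(\theta_1,\theta_2)$ with $|E|\le\delta$ has measure at most $C\delta s_4^{-1}\log(2+1/\delta)$. On the umklapp sheet the logarithm can be omitted, and $0$ is a regular value of $E$.*

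*Proof.* Put $\vartheta=\theta_1+\theta_2+\theta_3$ and $x_i=(\vartheta-\theta_i)/2$ for $i\le3$. Then $\sum x_i=\vartheta$ and $|\sin\vartheta|=s_4$. With $P=\prod\sin x_i$, we have $\sum_{i\le3}\sin\theta_i=\sin\vartheta+4P$.

On the normal sheet $E=8P$. Some $|\sin x_i|$ is at least $s_4/3$, so the product of the other two is $O(\delta/s_4)$. This gives the bound.

On the umklapp sheet $E=8P+4\sin\vartheta$. We may assume $\delta\le2s_4$. Then $|E|\le\delta$ implies $P/\sin\vartheta\in[-\frac34,-\frac14]$. With $c_i=\cot x_i$, the addition formula gives
$$c_1c_2+c_2c_3+c_3c_1=1+\frac{\sin\vartheta}P\le-\frac13 .$$
Hence $\sum_{i<j}(c_i-c_j)^2\ge2$. The derivatives of $P$ along $\sum x_i=\vartheta$ are $P(c_i-c_j)$, so $|\nabla E|\ge s_4/C$. On each coordinate line, $E$ is a trigonometric polynomial of bounded degree. Integrating over its intervals of monotonicity gives the bound. ∎

Since $E$ is Lipschitz, the same bounds hold for the proportion of grid points when $\delta\gtrsim1/N$.

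**Lemma 9.** *Let $A(s)=e^{-s\mathcal L_0}Ae^{s\mathcal L_0}$. The integral of $A(s)$ over an interval of length $\ell\le t$ has norm at most $Cn^2\sqrt{\ell\log t}$ on $\mathcal F_{\le n}$.*

*Proof.* We may assume $\ell\ge1$. It suffices to bound the underlying one- and two-particle operators, since second quantization costs a factor $Cn^2$.

The integral of $(A^-)^*$ has kernel $O\big(V^{-1}\omega(k)\min(\ell,|E|^{-1})\big)$, where $k$ is the incoming momentum and $E$ is the change of energy. Different $k$ have orthogonal images. By Lemma 8 and a dyadic sum over $|E|$, the squared norm is $O(\ell\log t)$. By (4), the same holds for $A^+$, since the commutator integrates to bounded boundary terms.

For $A^0$, fix the total momentum, and let $E$ and $E'$ be the energies of the incoming and outgoing pairs. The kernel is at most $CV^{-1}$ times
$$|E'|\min(\ell,|E-E'|^{-1})\le1+\min(|E|,|E'|)\,\min(\ell,|E-E'|^{-1}).$$
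On each of its two branches, $E'$ has the form $\varrho\cos(\theta'-\theta_0)$. So $\{|E'-E|\le\delta\}$ has measure $O(\sqrt{\delta/|E|})$. Indeed, this is trivial for $\delta>|E|/2$, and otherwise the set is empty unless $|\varrho|\ge|E|/2$. Schur's test gives the bound $O(\sqrt\ell)$. ∎

**Iterated integrals.** We use a dyadic argument familiar from rough path theory. Let $m_*=\lceil\log(1/\lambda)\rceil$, and compress $A$ to $\mathcal F_{\le2m_*+2}$. For an interval $\mathcal I$, let $W_m(\mathcal I)$ be the integral of $A(s_m)\cdots A(s_1)$ over $s_1<\dots<s_m$ in $\mathcal I$. With $b=Cm_*^{5/2}$, we have $\|A\|\le b$ and $\|W_1(\mathcal I)\|\le b|\mathcal I|^{1/2}$.

For $s\le t$, bisect $[0,s]$ repeatedly until the pieces have length at most one. This takes at most $4m_*$ generations. Let $y_m$ be the maximum of $\|W_m(\mathcal I)\|/(b|\mathcal I|^{1/2})^m$ over all the intervals that occur.

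If $\mathcal I_-$ and $\mathcal I_+$ are the halves of $\mathcal I$, then $W_m(\mathcal I)=\sum_{i=0}^mW_i(\mathcal I_+)W_{m-i}(\mathcal I_-)$. Since $2\cdot2^{-m/2}\le1$ for $m\ge2$, summing over generations gives
$$y_1\le1,\qquad y_m\le1+4m_*\sum_{0<i<m}y_iy_{m-i}.$$
Comparison with the Catalan recursion gives $y_m\le(Cm_*)^{m-1}$.

Let $f$ be real with $\|f\|\le1$, and put $\psi^{(m)}(s)=\lambda^me^{s\mathcal L_0}W_m([0,s])\Psi f$. For $m\le m_*$ the compression has no effect on these vectors. By the last bound, there is an absolute constant $C_*$ such that
$$C_{2m+6}\|\psi^{(m)}(s)\|\le\varpi^m\quad(1\le m\le m_*),\qquad\text{where }\varpi=\lambda\sqrt t\,m_*^{C_*}.$$
Take $C_0=4C_*+1$ in Theorem 2. Then $\varpi\to0$ and $\varpi^2=o(\lambda\sqrt t)$. By Proposition 3,
$$\Big\|(\partial_s-\mathcal L)\,I\sum_{m\le m_*}\psi^{(m)}(s)\Big\|\le C(\lambda\varpi^{m_*}+\lambda^2)\le C\lambda^2 .$$
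Duhamel's formula and unitarity give
$$e^{t\mathcal L}I\Psi f-I\Psi f=I\psi^{(1)}(t)+O(\varpi^2).$$
By (4) and (8), $A\Psi f=Q+\mathcal L_0K\Psi f$. The second term contributes only $O(\lambda)$ to $\psi^{(1)}(t)$. Since $t\to\infty$, we obtain
$$\|F_0(f)\circ\Phi_t-F_0(f)\|=(1+O(\lambda))\,\lambda\Big\|\int_0^te^{s\mathcal L_0}Q\,ds\Big\|+o(\lambda\sqrt t).\tag{21}$$

**The main term.** By (9),
$$\frac1t\Big\|\int_0^te^{s\mathcal L_0}Q\,ds\Big\|^2=\frac3{32}V^{-3}\sum|\Delta f|^2\,\frac{4\sin^2(tE/2)}{tE^2}.\tag{22}$$
The last factor has integral $2\pi$ in $E$. It is $O(t\langle tE\rangle^{-2})$, and its derivative is $O(t^2\langle tE\rangle^{-2})$.

Integrating Lemma 8 over $\theta_4$ shows that $\{|E|\le\delta\}$ has measure $O(\delta\log^2(2+1/\delta))$. So replacing the sum in (22) by an integral costs $O(tN^{-1}\log^2t)=o(1)$.

Now $\Delta f=\sum_i\varphi(\theta_i)$, where $\varphi(\theta)=2\sin\theta\,f(\sigma k)$ is odd and Lipschitz. On the normal sheet this gives $|\Delta f|\le C\min_i|\sin x_i|\le C|E|^{1/3}$. That sheet therefore contributes $o(1)$.

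On the umklapp sheet, symmetry allows us to replace $|\Delta f|^2$ by
$$\frac{4|\Delta f|^2\sin^2\theta_4}{\sum_i\sin^2\theta_i}\le Cs_4^2 .$$
For fixed $\theta_4$, the integral converges to $2\pi$ times the integral against $\delta(E)$, because $0$ is a regular value. By Lemma 8 it is bounded by $Cs_4$, so dominated convergence applies in $\theta_4$. The same argument gives the same limit for the Lorentzians in (1).

If at least three signs are equal, strict subadditivity of $\omega$ shows that $E=0$ forces two momenta to vanish. For fixed $\theta_4$ this leaves finitely many points, which do not contribute. Hence (22) tends to $2\langle f,Lf\rangle$.

The square of the left side of (21) equals $2\big(\mathcal C_0(f,f;0)-\mathcal C_0(f,f;t)\big)$. This proves the theorem for $f=g$ real. The map $(q_x,p_x)\mapsto(q_{-x},-p_{-x})$ preserves $\mu$ and each $|\alpha_k|^2$, and it reverses time. So $\mathcal C_0(g,f;t)$ is symmetric in real $f,g$, and polarization completes the proof. ∎
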